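\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathbb{M}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\SMT}{\operatorname{SMT}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\GGL}{Green--Griffiths--Lang}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}{Example}
\newtheorem*{ggl}{Green--Griffiths--Lang Conjecture}
\numberwithin{equation}{section}

\title[Bounded perturbations of arbitrary hypersurfaces]{The Green--Griffiths--Lang Conjecture for bounded perturbations of arbitrary hypersurfaces}
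\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in every dimension, an arbitrary hypersurface of large degree can be made to satisfy the {\GGL} Conjecture by changing a bounded number of prescribed coefficients. The bound depends only on the dimension, and two possible values for each coefficient are enough. In particular, the conjecture holds for a smooth hypersurface of large degree in $\PP^n$, and for its complement, unless one of the prescribed coefficients lies in the field generated over $\Q$ by the other coefficients. These results follow from a truncated second main theorem on any smooth projective variety, whose coefficient can be taken arbitrarily close to the degree in ratio.
\end{abstract}
\maketitle

\section{Introduction}

An \emph{entire curve} is a nonconstant holomorphic map from $\C$. The following conjecture is the central open problem about entire curves in algebraic varieties.

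\begin{ggl}
If $X$ is a smooth complex projective variety and $D$ is a simple normal crossing divisor with $K_X+D$ big, then the entire curves of $X\setminus D$ all lie in one proper closed algebraic subset of $X$.
\end{ggl}

Contreras, Cummings, Riedl and Torres \cite{CCRT} gave a test for the conjecture on the complement of a given smooth plane curve, with the aim of reaching all smooth curves of large degree. Guo, Hou and Xie have since proved the conjecture for surfaces \cite{GHX1}, together with a sharp second main theorem \cite{GHX2}.

In higher dimension, the problem of treating all smooth hypersurfaces of large degree is open. There are results for equations of special shape \cite{Green,MN}, for general hypersurfaces and their complements \cite{DMR,Siu,Darondeau,Brotbek,BD,BK}, and for almost every hypersurface \cite{GHX3}. The theorems on general hypersurfaces exclude a closed set of equations, and their proofs do not bound its complexity independently of the degree.

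We show that a bounded amount of freedom in the equation suffices, however large the degree and however special the other coefficients.

Throughout, $X\subset\PP^r$ is a smooth irreducible projective variety of dimension $n\geq1$, and the coordinates $x_0,\dots,x_n$ have no common zero on $X$. Let $P$ be a form of degree $d$ cutting out a divisor $D$ on $X$. Write $T_f$ for the characteristic function of an entire curve $f$, and $N_f^{(k)}$ for the counting function truncated at level $k$. We say that $P$ \emph{satisfies} $\SMT(\theta,k)$ if there is a closed algebraic set $Z\subsetneq X$, containing no prime divisor of degree $\geq d\deg X$, such that every entire curve $f$ not contained in $Z$ satisfies $f(\C)\not\subset D$ and
\[
 \theta\,d\,T_f(R)\leq N_f^{(k)}(R,D)
\]
for all $R$ outside a set of finite measure. If $\theta>0$, then $Z$ contains all entire curves of $X\setminus D$ and all entire curves of $D$. When $D$ is reduced and irreducible, it is not contained in $Z$. So this property gives the conclusion of the conjecture for $X\setminus D$ and for $D$.

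\begin{thm}\label{thm:main}
For every $n$ and $\varepsilon>0$ there are integers $k$ and $s$ with the following property. For every $X$ of dimension $n$ and every $d\geq d_0(X,\varepsilon)$, there are explicit monomials $M_1,\dots,M_s$ of degree $d$ such that, for every form $P$ of degree $d$ and every integer $q\geq2$, the form
\[
 P_t=P+t_1M_1+\dots+t_sM_s
\]
satisfies $\SMT(1-\frac1q-\varepsilon,\,k)$ in each of the following cases:
\begin{enumerate}
 \item[(I)] $X$ and $P$ are defined over a field $K\subset\C$, and each $t_j$ has degree at least $q$, possibly infinite, over $K(t_1,\dots,t_{j-1})$.
 \item[(II)] $t_j=c^{\,q^{s-j}}$, where $c$ is any complex number, with at most $sq^s$ exceptions.
 \item[(III)] $t$ is any point of a given product of $s$ subsets of $\C$ with $q$ elements each, with at most $\varepsilon q^s$ exceptions.
\end{enumerate}
\end{thm}

The monomials are listed in \eqref{eq:monomials}. Neither their number nor the number of exceptions depends on $d$ or $P$. Taking $q=2$ in (I) gives a criterion that applies to an individual equation.

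\begin{cor}\label{cor:field}
For every $n\geq2$ there are $s$ and $d_0$ such that, for $d\geq d_0$, there are $s$ prescribed monomials of degree $d$ with the following property. Let $D\subset\PP^n$ be defined by an irreducible form of degree $d$. Suppose that, for each prescribed monomial, its coefficient does not lie in the field generated over $\Q$ by the other coefficients. Then the entire curves of $D$ lie in a proper closed algebraic subset of $D$, and those of $\PP^n\setminus D$ lie in a proper closed algebraic subset of $\PP^n$.
\end{cor}

Case (III) shows that every smooth hypersurface is within a bounded number of sign choices of one that satisfies the conjecture.

\begin{cor}\label{cor:signs}
For every $n\geq2$ there are $s$ and $d_0$ with the following property. Let $P$ define a smooth hypersurface of degree $d\geq d_0$ in $\PP^n$, and let $c\neq0$ be small. For at least $99\%$ of the $2^s$ choices of signs, both the hypersurface
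\[
 P\pm cM_1\pm\dots\pm cM_s=0
\]
and its complement satisfy the {\GGL} Conjecture.
\end{cor}

We do not prove the conjecture for all smooth hypersurfaces: the unperturbed form may be one of the exceptions. The constants are effective, but we have not tried to make them small.

The closest earlier second main theorems are those of Huynh, Vu and Xie \cite{HVX} and of Brotbek and Deng \cite{BD}. For a general hypersurface of large degree they give $T_f\leq N_f^{(1)}+o(T_f)$. Theorem \ref{thm:main} has a coefficient proportional to $d$. For large $q$ it bounds the defect of $D$ by an arbitrarily small constant, as Griffiths' conjectured defect relation predicts for large $d$.

Our proof follows the pattern of Roth's method \cite{Roth}. We construct a polynomial $Q$ in the jets and in the coefficients $t$ that vanishes to high order on the jets of the universal hypersurface. An entire curve violating the theorem forces $Q$ to have almost the largest possible weighted multiplicity at $t$. This rarely happens, by the Schwartz--Zippel argument with multiplicities \cite{DKSS,GT}.

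To force the multiplicity, we move the coefficients while preserving the jet. This is the idea behind Siu's slanted vector fields \cite{Siu,Paun,Merker}, and the vectors \eqref{eq:syzygy} are a variant of the ones used there. The main new point is that the degree of $Q$ and the cost of these motions are both controlled to within a factor $1+O(\varepsilon)$. This is why two values per coefficient are enough.

Section \ref{sec:jets} sets up the family and its jets. Section \ref{sec:aux} constructs $Q$ and bounds its multiplicities. Section \ref{sec:moving} estimates the cost of moving the coefficients. Section \ref{sec:test} proves Theorem \ref{thm:main}, and Section \ref{sec:examples} gives the corollaries and examples.

\section{Jets of a Family of Hypersurfaces}\label{sec:jets}

\subsection{The Monomials}
It suffices to prove Theorem \ref{thm:main} with
\[
 \theta=1-\tfrac1q-9\varepsilon
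\]
in place of $1-\frac1q-\varepsilon$, and with $1/\varepsilon\geq20$ an integer. Put $\rho=20n/\varepsilon$. We choose integers in the following order:
\begin{itemize}
 \item $k$, large in terms of $n$ and $\varepsilon$;
 \item $L$, large in terms of $n$, $\varepsilon$ and $k$;
 \item $d$, large in terms of these and $X$.
\end{itemize}
Set
\[
 m_0=\Big\lfloor\frac{d}{L\rho^n}\Big\rfloor,\qquad m_a=\rho^am_0,\qquad s_a=L\rho^{n-a}\qquad(1\leq a\leq n).
\]
The number $d'=s_am_a$ is independent of $a$, and $0\leq d-d'<L\rho^n$.

Let $I$ be the set of pairs $\sigma=(a,i)$ with $1\leq a\leq n$ and $0\leq i\leq s_a$, ordered lexicographically. Put $S=\#I$ and
\begin{equation}\label{eq:monomials}
 M_{a,i}=x_0^{d-im_a}x_a^{im_a}.
\end{equation}
The indices with a given $a$ form the \emph{$a$-th edge}. An index is \emph{free} if $i>k$ and \emph{auxiliary} otherwise. The monomials $M_1,\dots,M_s$ of Theorem \ref{thm:main} are those with free index, in any order. Thus $s=\sum_a(s_a-k)$, and $S\leq2s$.

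We work with $P_t=P+\sum_{\sigma\in I}t_\sigma M_\sigma$. A point of $\C^s$ is regarded as a point of $\C^I$ whose auxiliary coordinates are zero.

\subsection{The Jet Equations}
Put $y_a=x_a/x_0$ and dehomogenize all forms, so that $M_{a,i}=y_a^{im_a}$. Let $\O_0$ be the coordinate ring of $X\cap\{x_0\neq0\}$, filtered by degree in $y_1,\dots,y_r$. The functions $y_1,\dots,y_n$ form a transcendence basis of $\C(X)$. Let $\partial_1,\dots,\partial_n$ be the corresponding derivations.

Choose a nonzero $\Delta\in\O_0$ such that $\Delta\partial_a\O_0\subset\O_0$ for all $a$, and such that $y_1,\dots,y_n$ are \'etale coordinates on $U=X\cap\{x_0\neq0,\ \Delta\neq0\}$. By induction on $|\gamma|$, there is a constant $c_1$, depending only on $X$, such that
\begin{equation}\label{eq:derivatives}
 \Delta^{2|\gamma|}\partial^\gamma g\in\O_0,\qquad
 \deg(\Delta^{2|\gamma|}\partial^\gamma g)\leq\deg g+c_1|\gamma|
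 \qquad(g\in\O_0).
\end{equation}

The space of $k$-jets of $U$ is $J=U\times\A^{nk}$. The coordinates $y_{a,j}$ on the second factor, with $1\leq j\leq k$, represent the derivatives of $y_a$. Let $F_j$ be the $j$-th total derivative of $P_t$, with the $t_\sigma$ held constant, and put $F=(F_0,\dots,F_k)$. The polynomial $\Delta^{2k}F_j$ has degree at most $2d$ in $\O_0$, at most $k$ in the $y_{a,j}$, and at most $1$ in $t$.

The matrix $A=\partial F/\partial t$ depends only on the jet. Its first $k+1$ columns form the Wronskian matrix of $1,y_1^{m_1},\dots,y_1^{km_1}$. Hence $A$ has rank $k+1$ on a nonempty open set $J^\circ\subset J$. Define
\[
 Y=\{F=0\}\subset J^\circ\times\A^I .
\]
This is a bundle of affine spaces over $J^\circ$. It is smooth and irreducible, of codimension $k+1$.

\section{The Auxiliary Polynomial}\label{sec:aux}

Let $\mu$ be a large and sufficiently divisible integer, chosen after $d$ and $P$. Put
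\[
 \bar\beta=\frac{(1+\varepsilon)\mu}{k+1},\qquad b=S\bar\beta .
\]
Let $V_\mu\subset\O_0[y_{a,j},t_\sigma]$ be the space of polynomials of degree at most $\varepsilon d\mu$ in $\O_0$, at most $nk^2\mu$ in the $y_{a,j}$, and at most $b$ in $t$.

\begin{prop}\label{prop:siegel}
For large $\mu$, the polynomials in $V_\mu$ whose $t$-derivatives of order less than $\mu$ all vanish on $Y$ form a subspace of dimension greater than $\frac12\dim V_\mu$.
\end{prop}

\begin{proof}
Let $\overline Y$ be the closure of $Y$ in $X\times\PP^{nk}\times\PP^S$. Let $N$ be the dimension of this product, and let $h_1,h_2,h_3$ be its hyperplane classes. Put $\mathcal F=2dh_1+kh_2+h_3$. For every nef class $\mathcal L$,
\begin{equation}\label{eq:bezout}
 \mathcal L^{N-k-1}\cdot\overline Y\leq\mathcal L^{N-k-1}\cdot\mathcal F^{k+1}.
\end{equation}
To see this, impose the equations $F_j=0$ one at a time over $J^\circ$. Each closure is a component of a divisor of class $\mathcal F$ on the preceding one, and $\mathcal F$ is nef.

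Over a general jet, $Y$ is an affine subspace of $\A^I$ transverse to the first $k+1$ coordinate directions. So it suffices to impose the vanishing of derivatives in those $k+1$ variables. There are $\binom{j+k}{k}$ such derivatives of order $j$, and each has degree at most $b-j$ in $t$. The number of conditions is therefore at most
\[
 \sum_{j<\mu}\binom{j+k}{k}\,h^0\big(\overline Y,\O(\varepsilon d\mu,\,nk^2\mu,\,b-j)\big).
\]
Put $B=b/\mu$ and $x=S/B=(k+1)/(1+\varepsilon)$. We may assume $x\leq k$ and $B\geq k+1$. For large $\mu$, each $h^0$ is given by the Hilbert polynomial of $\overline Y$, whose leading part is bounded by \eqref{eq:bezout}. On the other hand,
\[
 \dim V_\mu\sim\mu^N\deg X\;\frac{(\varepsilon d)^n}{n!}\,\frac{(nk^2)^{nk}}{(nk)!}\,\frac{B^S}{S!}.
\]
Expanding $\mathcal F^{k+1}$, we find that the upper limit of the number of conditions divided by $\dim V_\mu$ is at most
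\[
 \sum_{\substack{i_1+i_2+i_3=k+1\\ i_1\leq n}}
 \frac{(k+1)!}{i_1!\,i_2!\,i_3!}\Big(\frac{2n}{\varepsilon}\Big)^{i_1}x^{i_3}
 \cdot\int_0^1\frac{u^k}{k!}\Big(1-\frac uB\Big)^{S-k-1}du .
\]
The sum is at most
\[
 (n+1)(4n/\varepsilon)^n(x+1)^{k+1}\leq e^2(n+1)(4n/\varepsilon)^nx^{k+1}.
\]
In the integral, $(1-u/B)^{S-k-1}\leq e^{1-ux}$, and $u^ke^{-ux}$ increases on $[0,1]$. So the integral is at most $e^{1-x}/k!$. Since $(k+1)!\geq((k+1)/e)^{k+1}$, the product is at most
\[
 e^3(n+1)\Big(\frac{4n}{\varepsilon}\Big)^n(k+1)
 \bigg(\frac{e^{\varepsilon/(1+\varepsilon)}}{1+\varepsilon}\bigg)^{k+1}.
\]
The last base is less than $1$. Hence this expression is less than $\frac12$ when $k$ is large in terms of $n$ and $\varepsilon$.
\end{proof}

\begin{defn}
An exponent $\beta\in\N^I$ with $|\beta|\leq b$ is \emph{balanced} if, for all $a$ and all $0\leq j\leq s_a$,
\begin{equation}\label{eq:balanced}
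 \sum_{i\geq j}\beta_{a,i}\leq\bar\beta\Big(s_a-j+1+\frac{s_a}{\rho}\Big),\qquad
 \sum_i\beta_{a,i}^2\leq3\bar\beta^2s_a,\qquad
 \sum_{\sigma\text{ auxiliary}}\beta_\sigma\leq20n\mu .
\end{equation}
An exponent $\nu\in\N^I$ is \emph{admissible} if it is supported on the free indices and, for all $a$ and all $0\leq j\leq s_a$,
\begin{equation}\label{eq:admissible}
 \sum_{i\geq j}\nu_{a,i}\leq\bar\beta\Big(\frac{s_a-j+1}{q}+\frac{2s_a}{\rho}\Big).
\end{equation}
\end{defn}

\begin{cor}\label{cor:Q}
For large $\mu$ there is a nonzero $Q\in V_\mu$, involving only monomials $t^\beta$ with $\beta$ balanced, whose $t$-derivatives of order less than $\mu$ vanish on $Y$. If $X$ and $P$ are defined over $K$, then $Q$ can be chosen over $K$.
\end{cor}

\begin{proof}
Choose $\beta$ uniformly among exponents with $|\beta|\leq b$. Each coordinate has mean $b/(S+1)\leq\bar\beta$, and there are $n(k+1)$ auxiliary indices. By Markov's inequality, the last condition in \eqref{eq:balanced} fails with probability at most $1/10$.

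As $\mu\to\infty$, the vector $\beta/\bar\beta$ converges in law to $(SE_\sigma/(E_*+\sum_{\sigma'}E_{\sigma'}))_\sigma$, where $E_*$ and the $E_\sigma$ are independent exponential variables of mean $1$. Their second moment is $2$, and every $s_a$ is at least $L$. By the strong law of large numbers, the first two conditions hold with probability greater than $9/10$ for large $L$ and $\mu$.

So the polynomials with balanced exponents form a subspace of dimension at least $\frac45\dim V_\mu$. It meets the subspace of Proposition \ref{prop:siegel} nontrivially. Both subspaces are defined over $K$ if $X$ and $P$ are.
\end{proof}

Fix such $\mu$ and $Q$. Call $t\in\C^s$ a point of \emph{small multiplicity} if, for some admissible $\nu$, the derivative $\partial_t^\nu Q$ remains nonzero when the free variables are given the value $t$. Here the jet and the auxiliary variables remain indeterminate.

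\begin{prop}\label{prop:small}
In each case of Theorem \ref{thm:main}, apart from the stated exceptions, $t$ has small multiplicity and $P_t$ does not vanish identically on $X$.
\end{prop}

\begin{proof}
The monomials $M_1,\dots,M_s$ are linearly independent on $X$. So $P_t$ vanishes on $X$ for at most one $t$. In case (I) such a point would lie in $K^s$, which is excluded.

Expand $Q$ in a basis of $\O_0[y_{a,j},t_\sigma:\sigma\text{ auxiliary}]$, defined over $K$ in case (I). Choose a nonzero coefficient $\Psi(t_1,\dots,t_s)$. It suffices to find an admissible $\nu$ with $\partial^\nu\Psi(t)\neq0$.

Put $\Psi_s=\Psi$. Descending in $j$, let $\beta_j$ be the degree of $\Psi_j$ in $t_j$, and let $\Psi_{j-1}$ be its leading coefficient. Then $(\beta_1,\dots,\beta_s)$ is the free part of a balanced exponent.

Given $t$, define $\nu_1,\dots,\nu_s$ successively. Suppose that $\partial^{(\nu_1,\dots,\nu_{j-1})}\Psi_{j-1}(t_1,\dots,t_{j-1})\neq0$. Then
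\[
 G_j(u)=\partial^{(\nu_1,\dots,\nu_{j-1},0)}\Psi_j(t_1,\dots,t_{j-1},u)
\]
has degree exactly $\beta_j$. Let $\nu_j$ be its order of vanishing at $t_j$. At the end, $\partial^\nu\Psi(t)\neq0$.

\emph{Case} (I). The polynomial $G_j$ has coefficients in $K(t_1,\dots,t_{j-1})$, so $\nu_j\leq\beta_j/q$. By \eqref{eq:balanced}, the inequalities \eqref{eq:admissible} hold with at least $\bar\beta s_a/\rho\geq\bar\beta$ to spare.

\emph{Case} (II). Apply the preceding argument to $t_j=c^{\,q^{s-j}}$, with $K=\C$ and $c$ an indeterminate. We obtain $\nu\leq\beta/q$ such that
\[
 G(c)=(\partial^\nu\Psi)\big(c^{\,q^{s-1}},\dots,c^q,c\big)
\]
is a nonzero polynomial, of degree at most $q^{s-1}S\bar\beta$. It has fewer than $Sq^{s-1}\leq sq^s$ zeros of order greater than $\bar\beta$. At any other $c\in\C$, the chain rule gives $\nu'$ with $|\nu'|\leq\bar\beta$ and $\partial^{\nu+\nu'}\Psi(t)\neq0$. The exponent $\nu+\nu'$ is admissible.

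\emph{Case} (III). Choose $t$ uniformly in the product. Then $\nu_j$ depends only on $t_1,\dots,t_j$ and lies in $[0,\beta_j]$. Its conditional mean given $t_1,\dots,t_{j-1}$ is at most $\beta_j/q$. Fix one of the sums in \eqref{eq:admissible}. By the martingale form of Hoeffding's inequality \cite{Hoeffding}, it exceeds the corresponding sum of the $\beta_j/q$ by more than $\bar\beta s_a/\rho$ with probability at most
\[
 \exp\Big(-\frac{2(\bar\beta s_a/\rho)^2}{3\bar\beta^2s_a}\Big)=\exp\Big(-\frac{2s_a}{3\rho^2}\Big).
\]
The proportion of exceptions is therefore at most $q^{-s}+\sum_a(s_a+1)e^{-2s_a/(3\rho^2)}$. This is at most $\varepsilon$ for large $L$.
\end{proof}

\section{Moving the Coefficients Along an Entire Curve}\label{sec:moving}

Fix $t\in\C^s$ and an entire curve $f:\C\to X$ meeting $U$. By composition with $f$, we regard $y_a$ and $M_\sigma$ as elements of the field $\MM$ of meromorphic functions on $\C$. The $k$-jet of $f$, together with $t$, is an $\MM$-valued point $p$ of $J\times\A^I$. We write $\xi$ for the increments of the coordinates $y_a,y_{a,j}$ at $p$, where $a\leq n$, and $\tau$ for the increments of the $t_\sigma$.

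\subsection{Places}
For $R>1$, a \emph{place} is a point $v$ with $|v|\leq R$. If $|v|<R$, put $|g|_v=e^{-\ord_vg}$ for $g\in\MM$, and give $v$ the mass $\log(R/|v|)$, or $\log R$ if $v=0$. If $|v|=R$, put $|g|_v=|g(v)|$, and use normalized arc length. We omit $v$ from the notation, and use the maximum norm for vectors and matrices. Jensen's formula says that
\begin{equation}\label{eq:jensen}
 \int\log|g|=O(1)\qquad(g\in\MM,\ g\neq0).
\end{equation}
The function $H=\log\max(1,|y_1|,\dots,|y_r|)$ satisfies $\int H=T+O(1)$, where $T=T_f(R)$.

We write $\lesssim$ for an inequality that holds exactly at interior places and, on the circle, up to a factor independent of $v$ and $R$. Such factors contribute $O(1)$ to integrals of logarithms.

We use the logarithmic derivative lemma \cite{Hayman} in the following form. If $g\neq0$ is a rational function of $f$, then the mean of $\log^+|g^{(j)}/g|$ on the circle is $o(T)$ as $R\to\infty$ outside a set of finite measure. Only finitely many $g$ occur, and we always take $R$ outside their exceptional sets.

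A function $\Theta\geq0$ on the places is \emph{negligible} if $\int\Theta\leq(C+o(1))T$, with $C$ depending only on $X,\varepsilon,k,L$. Since $d$ is chosen after these, we may assume $C\leq m_0$ for the function in the next lemma.

Call the $a$-th edge \emph{active} if $y_a$ is nonconstant. Some edge is active, because $[x_0:\dots:x_n]$ is finite on $X$. A \emph{window} is a set of $k+1$ consecutive indices on an active edge.

\begin{lemma}\label{lem:theta}
There is a negligible function $\Theta$ with the following properties.
\begin{enumerate}
 \item[(a)] We have $(d-d')H\leq\Theta$, and $|M_\sigma^{(j)}|\leq e^\Theta|M_\sigma|$ for $j\leq k$.
 \item[(b)] For the first and last windows of each active edge, the matrix $W=(M_\sigma^{(j)}/M_\sigma)_{j,\sigma}$ is invertible, and $\|W^{-1}\|\lesssim e^\Theta$.
 \item[(c)] In the Taylor expansion at $p$, the coefficient of $\xi^\gamma\tau^\kappa$ is
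 \[
 \lesssim e^{dH+(1+|\gamma|)\Theta}\ \text{ for }F_j,\qquad
 \lesssim e^{\varepsilon d\mu H+(nk^2\mu+|\gamma|)\Theta}\ \text{ for }Q .
 \]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Theta_0=\log\max|g^{(j)}/g|$, where $0\leq j\leq k$ and $g$ ranges over the nonzero functions $y_a^i$ with $a\leq n$ and $0\leq i\leq d$. At an interior place, $\Theta_0\leq k$, and $\Theta_0=0$ unless some nonconstant $y_a$ has a zero or pole there. So $\int\Theta_0\leq(2nk+o(1))T$. The function $H$ is also negligible. This gives (a).

Distinct powers of a nonconstant function are linearly independent, so $\det W\neq0$. By Cramer's rule,
\[
 \max(1,\|W^{-1}\|)\lesssim e^{(k+1)\Theta_0}/|\det W| .
\]
Thus $\log^+\|W^{-1}\|$ is negligible by \eqref{eq:jensen}, which gives (b).

The function $\Theta_1=c_1H+2\log^+|1/\Delta|$ is negligible, again by \eqref{eq:jensen}. By \eqref{eq:derivatives}, we have $|\partial^\gamma g|\lesssim e^{(\deg g)H+|\gamma|\Theta_1}$ for $g\in\O_0$. Also $|y_a^{(j)}|\leq e^{H+\Theta_0}$. Each $F_j$ is a sum of derivatives of $P_t$ of order at most $k$, multiplied by monomials of degree at most $k$ in the $y_{a,j}$. Together with the degree bounds for $Q$, this gives (c). Take for $\Theta$ a suitable multiple of the sum of these negligible functions.
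\end{proof}

\subsection{Triangular Bases}
Let $A_0$ be the value of $A$ at $p$. Its columns are the vectors $(M_\sigma^{(j)})_{0\leq j\leq k}$. Let $a_0$ be the first active edge. Call the indices in its first window the \emph{pivots}. The pivot columns of $A_0$ are independent.

Put $\ell_a=\log^+|y_a|$ if the $a$-th edge is active, and $\ell_a=0$ otherwise. Define
\[
 H_a=\max(0,\ell_1,\dots,\ell_a),\qquad
 E_a=\Theta+k\sum_{\substack{a'\leq a\\ a'\text{ active}}}m_{a'}\big|\log|y_{a'}|\big|\qquad(0\leq a\leq n).
\]
Since $x_0,\dots,x_n$ have no common zero on $X$, we have $e^{H_n}\leq e^H\lesssim e^{H_n}$. Moreover,
\begin{equation}\label{eq:E}
 \int E_a\leq\big(4km_a+m_0+o(1)\big)T .
\end{equation}
Finally, set
\[
 \chi_{a,i}=\begin{cases}m_a\ell_a&\text{if }im_a\ell_a>d'H_{a-1},\\0&\text{otherwise,}\end{cases}
 \qquad
 \begin{aligned}
 \psi_{a,i}&=(k+1)\chi_{a,i}+E_{a-1}+\Theta,\\
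 \psi_*&=E_n+3\Theta .
 \end{aligned}
\]

\begin{prop}\label{prop:bases}
At every place there are the following objects over $\MM$.
\begin{enumerate}
 \item[(a)] A matrix $\Lambda$ with $A_0\Lambda=\operatorname{Id}$ and $\|\Lambda\|\lesssim e^{-dH+E_n+\Theta}$.
 \item[(b)] For each nonpivot index $\sigma$, a vector $e_\sigma\in\ker A_0$ with $\|e_\sigma\|\lesssim e^{\psi_\sigma}$. Its $\sigma$-coordinate is $1$, and its other nonzero coordinates are at pivots or at indices preceding $\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
We first show that, for $a\geq a_0$ and $\eta\in\MM^{k+1}$, the equation $A_0e=\eta$ has a solution supported on the first $a$ edges, with
\begin{equation}\label{eq:solve}
 \|e\|\lesssim\|\eta\|\,e^{-d'H_a+E_a}.
\end{equation}
Choose an active $a'\leq a$ with $\ell_{a'}=H_a$. Use the last window of this edge if $|y_{a'}|\geq1$, and the first window otherwise. On the chosen window,
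\[
 \log|M_\sigma|\geq d'H_a-km_{a'}\big|\log|y_{a'}|\big| .
\]
So \eqref{eq:solve} follows from Lemma \ref{lem:theta}(b). Taking $a=n$ proves (a).

For (b), let $\sigma=(a,i)$. If the $a$-th edge is inactive, then $M_\sigma$ is constant. Its column is a constant multiple of the column of the pivot $(a_0,0)$, and this gives $e_\sigma$.

Suppose the edge is active. If $i>k$, take the coordinate of $e_\sigma$ at $(a,j)$ to be the coefficient of $u^j$ in
\begin{equation}\label{eq:syzygy}
 u^{i-k-1}(u-y_a^{m_a})^{k+1},
\end{equation}
and take all other coordinates to be zero. This vector is in $\ker A_0$, because $(y_a(z')^{m_a}-y_a(z)^{m_a})^{k+1}$ vanishes to order at least $k+1$ at $z'=z$. Its norm is $\lesssim e^{(k+1)m_a\ell_a}$. Use it whenever $i>k$ and $\chi_{a,i}=m_a\ell_a$. This covers all nonpivots on the edge $a_0$, since $H_{a_0-1}=0$.

In the remaining cases $a>a_0$, and we cancel the column of $\sigma$ by applying \eqref{eq:solve} to the first $a-1$ edges. This gives
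\[
 \|e_\sigma\|\lesssim\exp\big((im_a\ell_a-d'H_{a-1})^++E_{a-1}+\Theta\big).
\]
If the first term in the exponent is nonzero, then $\chi_{a,i}=m_a\ell_a$, so $i\leq k$ and that term is at most $k\chi_{a,i}$.
\end{proof}

\subsection{Weights}
Fix a sequence of radii tending to infinity. After passing to a subsequence, the limits
\[
 \varphi_\sigma=\lim\frac1T\int\chi_\sigma
\]
exist. Define
\[
 w_{a,i}=(k+1)(\varphi_{a,i}+10m_{a-1}),\qquad w_*=10(k+1)m_n .
\]

\begin{lemma}\label{lem:weights}
The weights have the following properties.
\begin{enumerate}
 \item[(a)] The $w_\sigma$ are positive, nondecreasing in $\sigma$, and at most $w_*$.
 \item[(b)] We have $\int\psi_\sigma\leq(w_\sigma+o(1))T$ and $\int\psi_*\leq(w_*+o(1))T$.
 \item[(c)] If $\nu$ is admissible, then $\sum_\sigma\nu_\sigma w_\sigma\leq(\frac1q+5\varepsilon)\mu d$.
\end{enumerate}
\end{lemma}

\begin{proof}
The numbers $\varphi_{a,i}$ are nondecreasing in $i$ and lie in $[0,m_a]$. Hence
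\[
 10(k+1)m_{a-1}\leq w_{a,i}\leq10(k+1)m_a,
\]
which proves (a). Part (b) follows from \eqref{eq:E}.

For (c), count the indices $i\leq s_a=d'/m_a$ with $im_a\ell_a>d'H_{a-1}$. This gives
\[
 \sum_i\chi_{a,i}\leq d'(\ell_a-H_{a-1})^++m_a\ell_a=d'(H_a-H_{a-1})+m_a\ell_a .
\]
The first terms telescope, so $\sum_\sigma\varphi_\sigma\leq d+2m_n$. As $m_n\leq d/L$,
\[
 \sum_\sigma w_\sigma\leq(k+1)\Big(d+2m_n+\frac{20nd}{\rho}\Big)\leq(k+1)(1+2\varepsilon)d .
\]
Now sum by parts on each edge, using (a) and \eqref{eq:admissible}:
\[
 \sum_\sigma\nu_\sigma w_\sigma
 \leq\frac{\bar\beta}{q}\sum_\sigma w_\sigma+\frac{2\bar\beta}{\rho}\sum_as_aw_{a,s_a}
 \leq(1+\varepsilon)\Big(\frac{1+2\varepsilon}{q}+\varepsilon\Big)\mu d .
\]
The right side is at most $(\frac1q+5\varepsilon)\mu d$.
\end{proof}

\section{Multiplicities and the Green--Griffiths--Lang Test}\label{sec:test}

\begin{thm}\label{thm:test}
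If $t\in\C^s$ has small multiplicity and $P_t$ does not vanish identically on $X$, then $P_t$ satisfies $\SMT(\theta,k)$.
\end{thm}

\begin{proof}
\emph{Step 1: the exceptional set.}
Expand $Q$ at $t$ in the free variables only:
\[
 Q=\sum_\kappa\tau^\kappa g_\kappa,\qquad g_\kappa\in\O_0[y_{a,j},t_\sigma:\sigma\text{ auxiliary}].
\]
Some admissible $\nu$ has $g_\nu\neq0$. Decreasing an exponent preserves admissibility. So we may assume that $\nu$ is minimal, for the componentwise order, among all exponents with nonzero coefficient.

The total degree of $g_\nu$ in the $y_{a,j}$ and the auxiliary variables is at most $(nk^2+20n)\mu$. Let $g\in\O_0$ be a nonzero coefficient of a monomial of highest total degree. Define $Z$ as the union of $X\setminus U$ with the set of points of $U$ where $g$ has multiplicity at least $\mu$.

This is a proper closed subset of $X$. Since $\deg g\leq\varepsilon d\mu$, a prime divisor in $Z$ that meets $U$ has degree at most $\varepsilon d\deg X$. The components of $X\setminus U$ have degree bounded independently of $d$. So $Z$ satisfies the required degree condition.

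Let $f$ be an entire curve not contained in $Z$, and use the notation of Section \ref{sec:moving}. Some derivative of $g$ of order less than $\mu$ is not identically zero along $f$. Therefore
\begin{equation}\label{eq:order}
 \ord_pg_\nu\leq(nk^2+20n+1)\mu .
\end{equation}
Let $D$ be the divisor of $P_t$, and put $h=F_0(p)=P_t(f)\in\MM$. Suppose the conclusion fails for $f$. Then either $h=0$, or
\begin{equation}\label{eq:failure}
 N_f^{(k)}(R,D)\leq\theta dT
\end{equation}
along a sequence of nonexceptional radii tending to infinity. Define the weights using this sequence, or using any nonexceptional sequence if $h=0$.

\medskip\noindent\emph{Step 2: the leading term.}
Put $\zeta=F-F(p)$. The pivot columns of $A_0$ are independent, so
\[
 (\tau_\sigma)_{\sigma\text{ nonpivot}},\quad\xi,\quad\zeta
\]
are formal coordinates at $p$ over $\MM$. List them in this order. Give $\tau_\sigma$ the weight $w_\sigma$, and give each coordinate of $\xi$ and $\zeta$ the weight $w_*$.

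Order monomials by weight. Break ties lexicographically, starting with the exponent of the last variable. By Lemma \ref{lem:weights}(a), this is a monomial order in which the variables increase along the list. Let $c\in\MM\setminus\{0\}$ be the coefficient of the smallest monomial of $Q$, and let $\alpha=((\alpha_\sigma),\alpha_\xi,\alpha_\zeta)$ be its exponent.

All pivots are auxiliary, so the free $\tau_\sigma$ are among the new coordinates. By minimality of $\nu$, the coefficient of $\tau^\nu$ in these coordinates is the restriction of $g_\nu$ to the locus where the free $\tau_\sigma$ vanish. Its order is $\ord_pg_\nu$, and every variable has weight at most $w_*$. Lemma \ref{lem:weights}(c) and \eqref{eq:order} give
\begin{equation}\label{eq:upper}
 \wt(\alpha)\leq\big(\tfrac1q+5\varepsilon\big)\mu d+w_*(nk^2+20n+1)\mu<\big(\tfrac1q+6\varepsilon\big)\mu d .
\end{equation}
The last inequality holds for large $L$, because $w_*\leq10(k+1)d/L$.

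\medskip\noindent\emph{Step 3: the estimate at one place.}
Fix a place, and take $\Lambda$ and the $e_\sigma$ from Proposition \ref{prop:bases}. Since $F$ is affine in $t$, we can write
\[
 F(p+(\xi,\tau))=F(p)+G(\xi)+A(\xi)\tau,\qquad G(0)=0,\quad A(0)=A_0 .
\]
Introduce a variable $u_\sigma$ for each nonpivot, put $e(u)=\sum u_\sigma e_\sigma$, and substitute
\begin{equation}\label{eq:substitution}
 \tau=e(u)+\Lambda\big(A(\xi)\Lambda\big)^{-1}\big(\zeta-G(\xi)-A(\xi)e(u)\big).
\end{equation}
Then $F=F(p)+\zeta$, so the two meanings of $\zeta$ agree. Let $\widetilde Q(u,\xi,\zeta)$ be the result of substituting in $Q$. It is a power series in $u$ and $\xi$, and a polynomial of degree at most $b$ in $\zeta$. We need three facts about it.

First, the coefficient of $\widetilde Q$ with exponent $\alpha$ is $c$. Indeed, $A_0e(u)=0$. So modulo $(\xi,\zeta)$, each nonpivot $\tau_\sigma$ equals $u_\sigma$ plus a linear combination of later $u_{\sigma'}$. Thus each variable is replaced by itself plus larger monomials, which preserves the smallest term.

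Second, $\widetilde Q$ vanishes to order at least $\mu$ at $\zeta=-F(p)$. For this value of $\zeta$, formula \eqref{eq:substitution} defines an $\MM[[u,\xi]]$-valued point of $Y$. Moreover, $\tau$ is affine in $\zeta$. So the assertion follows from Corollary \ref{cor:Q}.

Third, $\widetilde Q$ is bounded on a suitable polydisc. Give the variables $u_\sigma$, $\xi$ and $\zeta$ the respective radii
\[
 e^{-\psi_\sigma},\qquad e^{-\psi_*},\qquad e^{dH-\psi_*}.
\]
Say that a series has \emph{size} $\lesssim B'$ if each coefficient, multiplied by the corresponding product of radii, is $\lesssim B'$. The implied constant may depend on the monomial.

By Lemma \ref{lem:theta}(c), the series $G(\xi)$ and $A(\xi)-A_0$ have size $\lesssim e^{dH-E_n-\Theta}$. So does $\zeta$. The vector $e(u)$ has size $\lesssim1$. By the bound for $\Lambda$, the matrix $A(\xi)\Lambda$ has size $\lesssim1$. Its constant term is the identity, so its inverse also has size $\lesssim1$. It follows that \eqref{eq:substitution} has size $\lesssim1$. Applying Lemma \ref{lem:theta}(c) to $Q$, we see that $\widetilde Q$ has size $\lesssim e^{\varepsilon d\mu H+nk^2\mu\Theta}$.

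Put $\lambda=\min(1,\|F(p)\|e^{-dH+\psi_*})$. If $\lambda<1$, the point $-F(p)$ lies within the radius assigned to $\zeta$. Expanding $\widetilde Q$ about this point preserves its size, and only terms of degree at least $\mu$ in $\zeta+F(p)$ occur. Expanding back about $\zeta=0$ gains the factor $\lambda^{(\mu-|\alpha_\zeta|)^+}$ in the coefficient with exponent $\alpha$. So in all cases
\begin{equation}\label{eq:local}
\begin{split}
 |c|\lesssim\lambda^{(\mu-|\alpha_\zeta|)^+}\exp\Big(&\varepsilon d\mu H+nk^2\mu\Theta+\sum_\sigma\alpha_\sigma\psi_\sigma\\
 &+(|\alpha_\xi|+|\alpha_\zeta|)\psi_*-|\alpha_\zeta|\,dH\Big).
\end{split}
\end{equation}
If $h=0$, then $F(p)=0$. The second fact then gives $|\alpha_\zeta|\geq\mu$, and the factor involving $\lambda$ is omitted.

\medskip\noindent\emph{Step 4: integration.}
Suppose first that $h\neq0$. We have $F(p)=(h,h',\dots,h^{(k)})$. At every interior place, $\log(\|F(p)\|/|h|)\leq k$. Away from $f^{-1}\{x_0=0\}$, it is at most $\min(k,\ord_vf^*D)$. By \eqref{eq:jensen} and the logarithmic derivative lemma,
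\[
 \int\log\|F(p)\|\leq N_f^{(k)}(R,D)+(k+o(1))T .
\]
Together with \eqref{eq:failure}, this gives
\[
 \int\log\frac1\lambda\geq(\vartheta-o(1))T,\qquad\text{where }\vartheta=(1-\theta)d-w_*-k .
\]
Note that $0<\vartheta\leq d$.

Now integrate the logarithm of \eqref{eq:local}, divide by $T$, and pass to the limit. By \eqref{eq:jensen} and Lemma \ref{lem:weights}(b), whether or not $h=0$, we obtain
\[
 \mu\vartheta\leq|\alpha_\zeta|\,d+(\mu-|\alpha_\zeta|)^+\vartheta\leq\varepsilon d\mu+Cnk^2\mu+\wt(\alpha).
\]
Here $C$ is the constant of the negligible function $\Theta$. Our choices of $L$ and $d$ ensure that $w_*\leq\varepsilon d$ and $k+Cnk^2\leq\varepsilon d$. Hence
\[
 \wt(\alpha)\geq(1-\theta-3\varepsilon)\mu d=\big(\tfrac1q+6\varepsilon\big)\mu d .
\]
This contradicts \eqref{eq:upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine Proposition \ref{prop:small} with Theorem \ref{thm:test}. The conditions imposed on $k$ and $L$, and hence the number $s$, depend only on $n$ and $\varepsilon$. The conditions on $d$ also depend on $X$, but not on $P$, $q$ or $t$.
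\end{proof}

\section{Examples}\label{sec:examples}

In this section $X=\PP^n$ with $n\geq2$, and $\varepsilon=1/100$ unless stated otherwise.

\subsection{Algebraic Coefficients}

\begin{proof}[Proof of Corollary \ref{cor:field}]
Let $t_j$ be the coefficient of $M_j$, and let $P$ be the sum of the remaining terms. Let $K$ be the field generated by the coefficients of $P$. By hypothesis, $t_j\notin K(t_1,\dots,t_{j-1})$. So Theorem \ref{thm:main}(I) applies with $q=2$.
\end{proof}

\begin{example}
Let $p_1,\dots,p_s$ be distinct primes, and let $P$ be any form of degree $d\geq d_0$ with rational coefficients. Then
\[
 P+\sqrt{p_1}\,M_1+\dots+\sqrt{p_s}\,M_s
\]
satisfies $\SMT(0.49,k)$. The same number field serves for all $P$ and all $d$.
\end{example}

\begin{example}
Let $\varepsilon>0$ be arbitrary and let $q\geq\max(2,1/\varepsilon)$. For every rational form $P$ of large degree $d$, case (I) applies to $P+\sum_j2^{1/q^j}M_j$. If $D$ is its zero divisor, then every Zariski dense entire curve satisfies
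\[
 (1-2\varepsilon)\,d\,T_f(R)\leq N_f^{(k)}(R,D)
\]
outside a set of finite measure, with $k$ independent of $d$.
\end{example}

\subsection{Finite Lists of Perturbations}

\begin{proof}[Proof of Corollary \ref{cor:signs}]
For small $c$, all $2^s$ hypersurfaces are smooth, hence reduced and irreducible. Apply Theorem \ref{thm:main}(III) to $\{c,-c\}^s$.
\end{proof}

\begin{example}
Let $P$ be any form of degree $d\geq d_0$ with integer coefficients. By case (II), there is an integer $1\leq c\leq s2^s+1$ such that $P+\sum_jc^{2^{s-j}}M_j$ satisfies $\SMT(0.49,k)$.
\end{example}

\subsection{Inconclusive Cases}
Exceptions must be allowed in (II) and (III), since the perturbed form could be $x_0^d$. Our argument does not show that the exceptions are singular. That would prove the conjecture for all smooth hypersurfaces of large degree and their complements.

The set $Z$ cannot be dispensed with either: no bounded list of perturbations produces hyperbolicity.

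\begin{prop}
Let $n\geq3$, and let $G_1,\dots,G_N$ be forms of degree $d\geq N$ on $\PP^n$. There is a form $P$ of degree $d$ such that each $P+G_j$ vanishes on a line.
\end{prop}

\begin{proof}
Choose pairwise disjoint lines $\Gamma_1,\dots,\Gamma_N$. For $i\neq j$, every linear form on $\Gamma_j$ extends to a linear form on $\PP^n$ that vanishes on $\Gamma_i$. Factor the binary form $G_j|_{\Gamma_j}$ into linear forms. Extending the factors gives a form $G_j'$ that agrees with $G_j$ on $\Gamma_j$ and vanishes on the other lines. Take $P=-\sum_jG_j'$.
\end{proof}

\end{document}
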